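\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
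\DeclareMathOperator{\Lie}{Lie}

\title{The gonality of curves dominating many elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $j$-invariants of the elliptic curves dominated by a complex curve of gonality $k$ generate a field of transcendence degree less than $8k^2$, whatever the genus of the curve. For hyperelliptic curves the transcendence degree is at most $3$, and this is sharp. The same bounds hold for very general members of independent non-isotrivial families of curves.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the gonality of a curve that is required to cover many unrelated curves at once. All varieties are defined over $\CC$. Given smooth connected projective curves $X_1,\dots,X_r$, put
\[
\gon(X_1,\dots,X_r)\ =\ \min_C\ \gon(C),
\]
where $C$ runs over the smooth connected projective curves admitting a non-constant map to every $X_i$. For $r=2$ this is the joint covering gonality of Lazarsfeld and Martin \cite{LM}. No bound is imposed on the genus of $C$ or on the degrees of the maps.

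For elliptic curves $E_1,\dots,E_r$ the invariant has a Diophantine meaning: it is the least degree of an extension of $\CC(t)$ over which every $E_i$ acquires a non-constant point. It equals $2$ exactly when the $E_i$ have a simultaneous quadratic twist of positive rank over $\CC(t)$. Equivalently, the Kummer variety $(E_1\times\dots\times E_r)/\pm1$ contains a rational curve dominating each $E_i/\pm1$. Curves of low genus on these Kummer varieties are the usual source of simultaneous twists of positive rank over number fields (see \cite{KW,Im}).

An elementary construction, recalled in Remark~\ref{rem:three}, shows that $\gon(E_1,E_2,E_3)=2$ for any three elliptic curves. In the other direction, Im, Larsen and Zhan \cite{ILZ} proved that $\gon(E_1,\dots,E_r)>2$ when $r\ge7$ and the $E_i$ are very general. This leaves two problems: to decide the cases $r=4,5,6$, and to decide whether the invariant is unbounded as $r$ grows. We settle both.

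\begin{theoremalpha}\label{thmA}
If $E_1,\dots,E_4$ are elliptic curves whose $j$-invariants are algebraically independent over $\QQ$, then
\[
\gon(E_1,E_2,E_3,E_4)\ >\ 2 .
\]
Thus $r$ very general elliptic curves are dominated by a single hyperelliptic curve if and only if $r\le3$.
\end{theoremalpha}

\begin{theoremalpha}\label{thmB}
If $E_1,\dots,E_r$ are elliptic curves whose $j$-invariants are algebraically independent over $\QQ$, then
\[
\gon(E_1,\dots,E_r)\ >\ \sqrt{r/8}.
\]
Equivalently, the $j$-invariants of all the elliptic curves dominated by a given curve of gonality $k$ generate a field of transcendence degree less than $8k^2$.
\end{theoremalpha}

To our knowledge, no bound independent of the genus was previously available for any $k\ge3$. An irreducible curve through two general points of $E_1\times\dots\times E_r$ dominates every factor. So Theorem~\ref{thmB} also shows that the connecting gonality of a very general such product, in the sense of \cite{BDELU}, tends to infinity with $r$, although its covering gonality is $2$.

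Both results extend to arbitrary families of curves, provided that the families move independently.

\begin{theoremalpha}\label{thmC}
For $1\le i\le r$, let $\mathcal X_i\to B_i$ be a non-isotrivial family of smooth connected projective curves over an irreducible variety. Let $X_1,\dots,X_r$ be the fibers over a very general point of $B_1\times\dots\times B_r$. Then
\[
\gon(X_1,\dots,X_r)\ >\ \sqrt{r/8},
\]
and $\gon(X_1,\dots,X_r)>2$ as soon as $r\ge4$.
\end{theoremalpha}

These statements should be compared with known results on very general abelian varieties. Pirola \cite{Pirola} showed that in dimension at least $3$ they contain no hyperelliptic curves, and Alzati and Pirola \cite{AP} treated trigonal curves. Voisin \cite{Voisin} proved that the least gonality of a curve goes to infinity with the dimension, and Martin \cite{Martin} obtained a linear bound. These theorems give no information on products, which always contain curves of gonality $2$. On the other hand, Theorem~\ref{thmB} implies a qualitative form of Voisin's theorem (Remark~\ref{rem:voisin}).

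The proofs begin, as in the papers just cited, with Mumford's method of traces of holomorphic forms \cite{Mumford}. Together with a linear version of Kneser's addition theorem, it bounds how much a $k$-gonal curve can move in some of the factors when the remaining factors are varied. For $k=2$ the curve cannot move at all. This is Pirola's rigidity theorem, which is also used in \cite{ILZ}, and Theorem~\ref{thmA} then follows from a count of branch points. For larger $k$ the pencils become rational curves moving on a variety of dimension at most $2k-3$. We bound the anticanonical degree of these curves from below by the poles of certain vector fields, and from above by bend and break. Comparing the two estimates gives Theorem~\ref{thmB}.

\section{Preliminaries and proof of Theorem~\ref{thmA}}\label{sec:prelim}

It is no harder to work with abelian varieties than with elliptic curves. By a \emph{configuration of type $(r,k)$} we mean the following data:
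\begin{itemize}
\item for $1\le i\le r$, an abelian scheme $\cA_i\to T_i$ over a smooth connected curve, whose very general fiber is simple and whose Kodaira--Spencer class is nowhere zero;
\item a smooth connected variety $S$ with an \'etale map to $T=T_1\times\dots\times T_r$;
\item a smooth projective family of connected curves $\cC\to S$, with a finite $S$-morphism
\[
\pi\colon\cC\longrightarrow P=\PP^1\times S
\]
of degree $k$;
\item $T_i$-morphisms $x_i\colon\cC\to\cA_i$ that are non-constant on every fiber of $\cC\to S$.
\end{itemize}
Necessarily $k\ge2$. We are free to replace $S$ and the $T_i$ by dense open subsets.

Suppose that a curve with a map of degree $k$ to $\PP^1$ dominates elliptic curves $E_1,\dots,E_r$ with algebraically independent $j$-invariants. Take each $\cA_i\to T_i$ to be the Legendre family. The curve and its maps are defined over a finitely generated extension of $\overline\QQ(T)$. Spreading out and passing to a multisection over $T$, we obtain a configuration of type $(r,k)$. So our task is to bound $r$ in terms of $k$ for an arbitrary configuration.

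Fix a configuration. Summing $x_i$ over the fibers of $\pi$ gives a morphism $\Tr(x_i)\colon P\to\cA_i$. It factors through $S$, because abelian varieties contain no rational curves. After replacing $x_i$ by $kx_i-\Tr(x_i)$, we may assume that
\begin{equation}\label{eq:tracezero}
\Tr(x_i)=0\qquad(1\le i\le r).
\end{equation}
We may also assume that $T_i$ carries an \'etale function $\tau_i$, and that the Lie algebra of $\cA_i\to T_i$ has been trivialized. For $I\subseteq\{1,\dots,r\}$, we write $T_I$, $\cA_I$ and $x_I$ for the products indexed by $I$.

Put $K=\CC(P)$ and $F=\CC(\cC)$, and let $t$ be the coordinate on $\PP^1$. The rational vector fields on $P$ form a $K$-vector space with basis $\partial_t,\partial_1,\dots,\partial_r$ dual to $dt,d\tau_1,\dots,d\tau_r$. Each of them lifts uniquely to a rational vector field on $\cC$. We say that $v$ \emph{kills} a rational map $y$ defined on $\cC$ if $dy(v)=0$. This means that $v$, viewed as a derivation of $F$, annihilates the function field of the image of $y$.

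For $J\subseteq\{1,\dots,r\}$, let $\fD_J$ be the $K$-span of $\partial_t$ and the $\partial_j$ with $j\in J$. Let $I$ be non-empty and disjoint from $J$, and let $n$ be the relative dimension of $\cA_I\to T_I$. For $v\in\fD_J$ the vector $dx_I(v)$ is tangent to the fibers of $\cA_I\to T_I$. Hence we have a $K$-linear map
\[
\varphi\colon\fD_J\longrightarrow F^n,\qquad v\longmapsto dx_I(v).
\]
Denote by $\rho(I,J)$ its rank over $K$. Since $\varphi(\partial_t)\neq0$, this rank is positive.

\begin{proposition}\label{prop:rank}
One has $\rho(I,J)\le2k-3$.
\end{proposition}

The case $k=2$ is Pirola's rigidity theorem \cite{Pirola}. Voisin \cite{Voisin} proved a related bound on the dimension of orbits for rational equivalence. We will use the following theorem of Hou, Leung and Xiang \cite{HLX}. Let $F/H$ be a finite separable extension, let $U,U'\subseteq F$ be non-zero $H$-subspaces, and write $UU'$ for the span of all products. If $\{h\in F\mid hUU'\subseteq UU'\}=H$, then
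\begin{equation}\label{eq:kneser}
\dim_H UU'\ \ge\ \dim_H U+\dim_H U'-1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Set $a=\varphi(\partial_t)\in F^n$. We first show that for any intermediate field $K\subseteq H\subseteq F$,
\begin{equation}\label{eq:subfield}
\Tr_{F/H}(a)=0\quad\Longrightarrow\quad\Tr_{F/H}\circ\,\varphi=0 .
\end{equation}
Consider the point $z=\Tr_{F/H}(x_I)\in\cA_I(H)$. It satisfies $dz(v)=\Tr_{F/H}\varphi(v)$ for $v\in\fD_J$. If $\partial_t$ kills $z$, then $z$ is defined over $\CC(S)$, because the fibers of $\cC\to S$ are connected. Then $[H:K]\cdot z=\Tr_{H/K}(z)=0$ by \eqref{eq:tracezero}. So $z$ is a torsion point. It is therefore algebraic over $\CC(T_I)$ and is killed by $\fD_J$. This proves \eqref{eq:subfield}.

There are only finitely many intermediate fields. After a general linear change of coordinates with complex coefficients, we can therefore suppose that the first coordinate $a_1$ of $a$ satisfies $\Tr_{F/H}(a_1)\ne0$ whenever $\Tr_{F/H}(a)\neq0$. In particular $a_1\ne0$. Write $\varphi=(\varphi_1,\dots,\varphi_n)$, and put
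\[
U_s\ =\ \varphi_s\big(\ker\varphi_1\cap\dots\cap\ker\varphi_{s-1}\big)\ \subseteq\ F .
\]
Then $\rho(I,J)=\sum_s\dim_KU_s$. By \eqref{eq:tracezero} the elements of $U_1$ have trace zero, so $\dim_KU_1\le k-1$.

We assert that for $p\ge0$, for $2\le s_1<\dots<s_p$, and for $u_q\in U_{s_q}$, one has
\begin{equation}\label{eq:products}
\Tr_{F/K}(a_1u_1\cdots u_p)=0 .
\end{equation}
Let $S'$ be a general fiber of $S\to\prod_{i\notin J}T_i$. Over $S'$ the $\varphi_s$ are holomorphic $1$-forms on $\cC|_{S'}$, pulled back from a fixed abelian variety. The trace of $\varphi_1\wedge\varphi_{s_1}\wedge\dots\wedge\varphi_{s_p}$ is then a holomorphic form on $\PP^1\times S'$, so its contraction with $\partial_t$ vanishes. Choose $v_q\in\fD_J$ with $\varphi_{s_q}(v_q)=u_q$ and $\varphi_s(v_q)=0$ for $s<s_q$. The value of $\varphi_1\wedge\varphi_{s_1}\wedge\dots\wedge\varphi_{s_p}$ on $(\partial_t,v_1,\dots,v_p)$ is a triangular determinant equal to $a_1u_1\cdots u_p$. This gives \eqref{eq:products}.

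Now let $W=(K+U_2)\cdots(K+U_n)$, with $W=K$ if $n=1$. By \eqref{eq:products} we have $\Tr_{F/K}(a_1W)=0$, so $\dim_KW\le k-1$. The set $H=\{h\in F\mid hW\subseteq W\}$ is an intermediate field, and it is contained in $W$ because $1\in W$. Hence $\Tr_{F/K}(a_1H)=0$, which says that $\Tr_{F/H}(a_1)=0$. By the choice of coordinates and \eqref{eq:subfield}, every $U_s$ lies in the kernel of $\Tr_{F/H}$. In particular $U_s\cap H=0$, so
\[
\dim_K(H+HU_s)\ \ge\ [H:K]+\dim_KU_s .
\]
We have $W=(H+HU_2)\cdots(H+HU_n)$. An element of $F$ stabilizing a partial product stabilizes $W$, so every partial product has stabilizer exactly $H$. Applying \eqref{eq:kneser} repeatedly, we get
\[
k-1\ \ge\ \dim_KW\ \ge\ [H:K]+\sum_{s\ge2}\dim_KU_s .
\]
Thus $\rho(I,J)\le(k-1)+(k-2)$.
\end{proof}

The other ingredient of Theorem~\ref{thmA} is a statement about fiber products.

\begin{lemma}\label{lem:three}
Let $W_l\to V$ $(l=1,2,3)$ be finite maps of smooth connected projective curves. Assume that each has a branch point $q_l\in V$ over which the other two are unramified. Then every irreducible component of $W_1\times_VW_2\times_VW_3$ has positive geometric genus.
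\end{lemma}

\begin{proof}
Let $G$ be the fundamental group of the complement in $V$ of all the branch points. It acts transitively on the fiber $\Phi_l$ of $W_l\to V$. The normalization $W$ of a component of the fiber product corresponds to an orbit $\Phi\subseteq\Phi_1\times\Phi_2\times\Phi_3$.

Let $\sigma_l\in G$ be a loop around $q_l$, and let $N_l$ be the normal subgroup that it generates. Then $N_l$ acts trivially on $\Phi_m$ for $m\ne l$, and its orbits on $\Phi_l$ have a common size $n_l\ge2$. Consequently $\Phi$ is a union of products $O_1\times O_2\times O_3$, where $O_l$ is an $N_l$-orbit. Number the covers so that $n_1\le n_2,n_3$.

The $G$-set $\Phi/N_1$ defines a factorization $W\to W'\to V$, in which $W\to W'$ has degree $n_1$ and $W'\to V$ is unramified over $q_1$. Since $\Phi$ surjects onto $\Phi_1$, it contains a product $O_1\times O_2\times O_3$ such that $\sigma_1$ acts non-trivially on $O_1$. So $\sigma_1$ has at least $n_2n_3$ non-trivial cycles on $\Phi$. The ramification divisor of $W\to W'$ therefore has degree at least
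\[
n_2n_3\ \ge\ n_1^2\ >\ 2n_1-2 .
\]
By the Riemann--Hurwitz formula, $W$ is not rational.
\end{proof}

Theorem~\ref{thmA} follows from the next statement, together with Remark~\ref{rem:three}.

\begin{theorem}\label{thm:two}
A configuration of type $(r,2)$ has $r\le3$.
\end{theorem}

\begin{proof}
Suppose that $r\ge4$. Choose a countable algebraically closed field $\Omega\subset\CC$ over which the configuration is defined. Choose $s\in S(\CC)$ such that the numbers $\tau_i(s)$ are algebraically independent over $\Omega$, and let $\Omega_I\subset\CC$ be the algebraic closure of $\Omega(\tau_i(s)\mid i\in I)$. Write $C$ and $A_i$ for the fibers at $s$.

By Proposition~\ref{prop:rank}, applied with $J$ the complement of $I$, the closure of $x_I(\cC)$ is generically a family of curves over $T_I$. The curve $x_I(C)$ is a component of one of its general fibers, so it is defined over $\Omega_I$. Let $Y_I$ be its normalization. By \eqref{eq:tracezero}, the involution of $C$ over $\PP^1$ is compatible with multiplication by $-1$, which acts non-trivially on $Y_I$. Put $V_I=Y_I/\pm1$. For $l=2,3,4$ we obtain maps
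\[
\PP^1\longrightarrow V_{1l}\longrightarrow V_1
\]
whose composition does not depend on $l$. The second map is defined over $\Omega_{1l}$.

We assert that $V_{1l}\to V_1$ has a branch point $q_l$ that is not defined over $\Omega_1$. Suppose otherwise. The function field of $Y_{1l}$ is the compositum of those of $V_{1l}$ and $Y_1$, so all the branch points of $Y_{1l}\to V_1$ are defined over $\Omega_1$. Then $Y_{1l}$ has a model over $\Omega_1$. So does the simple abelian variety $A_l$, being a quotient of the Jacobian of $Y_{1l}$. This is impossible, because $\cA_l\to T_l$ is non-isotrivial and $\tau_l(s)$ is transcendental over $\Omega_1$.

For distinct $l,m\in\{2,3,4\}$ we have $\Omega_{1l}\cap\Omega_{1m}=\Omega_1$, so $q_l$ is not a branch point of $V_{1m}\to V_1$. But $\PP^1$ dominates a component of $V_{12}\times_{V_1}V_{13}\times_{V_1}V_{14}$. This contradicts Lemma~\ref{lem:three}.
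\end{proof}

\begin{remark}\label{rem:three}
The following well-known construction shows that the bound is attained. Write $E_i$ as $y^2=x(x-1)(x-\lambda_i)$ for $i=1,2,3$; we may assume the $\lambda_i$ distinct. The field
\[
\CC(x)\Big(\sqrt{(x-\lambda_1)(x-\lambda_2)},\ \sqrt{(x-\lambda_1)(x-\lambda_3)}\Big)
\]
defines a $(\ZZ/2)^2$-cover of $\PP^1$ with three branch points, so it is rational. Adjoining a square root of $x(x-1)(x-\lambda_1)$ gives a quadratic extension containing the function fields of all three curves.
\end{remark}

\section{Proof of Theorem~\ref{thmB}}\label{sec:general}

We prove the following more general statement.

\begin{theorem}\label{thm:general}
A configuration of type $(r,k)$ satisfies
\[
r\ \le\ (4k+3)(2k-3)-1+\log_2k\ <\ 8k^2 .
\]
\end{theorem}

Two lemmas are needed. For $\tau\in T_l$, let $A$ be the fiber of $\cA_l$ over $\tau$, and consider the Kodaira--Spencer extension
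\begin{equation}\label{eq:KS}
0\longrightarrow T_A\longrightarrow T_{\cA_l}|_A\xrightarrow{\ d\tau_l\ }\cO_A\longrightarrow0 .
\end{equation}
Let $\mathcal Q_l\to\cA_l$ be the bundle of lines in the absolute tangent bundle $T_{\cA_l}$, and let $Q_l\to A$ be its fiber over $\tau$. The form $d\tau_l$ is a section of $\cO(1)$. We write $Q_l^\circ\subseteq Q_l$ for the open set where it does not vanish, which is a bundle of affine spaces over $A$. Lifting curves to this bundle is a device familiar from the work of Grauert \cite{Grauert} and Buium \cite{Buium} on Diophantine problems over function fields.

\begin{lemma}\label{lem:nef}
For very general $\tau$, the line bundle $\cO(1)$ is nef on $Q_l$, and it has positive degree on every complete curve that meets $Q_l^\circ$.
\end{lemma}

\begin{proof}
The dual of $T_{\cA_l}|_A$ is an extension of trivial bundles, so $\cO(1)$ is nef. Let $D$ be the normalization of an irreducible curve of degree zero that meets $Q_l^\circ$. Then $D$ maps into $Q_l^\circ$. Hence $D\to A$ is non-constant, and the pullback of \eqref{eq:KS} to $D$ splits. Since $A$ is simple, $D$ generates $A$, so $H^1(A,\cO_A)\to H^1(D,\cO_D)$ is injective. The class of \eqref{eq:KS} in $H^1(A,\cO_A)\otimes\Lie A$ therefore vanishes, contrary to our assumptions.
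\end{proof}

The second lemma is a form of bend and break, proved by the method of Miyaoka and Mori \cite{MM}.

\begin{lemma}\label{lem:bb}
Let $L$ be a nef line bundle on a projective variety $X$, and let $U\subseteq X$ be an open set such that $L$ has positive degree on every curve meeting $U$. Consider a non-constant family of morphisms $g_b\colon\PP^1\to X$ of $L$-degree $w$, parametrized by an irreducible curve, whose general member meets $U$. If $g_b(t_1),\dots,g_b(t_n)$ are independent of $b$ for distinct points $t_1,\dots,t_n\in\PP^1$, then $n\le2w$.
\end{lemma}

\begin{proof}
Let $D$ be the smooth projective model of the parameter curve. Resolve the rational map $\PP^1\times D\dashrightarrow X$ by a sequence of point blow-ups, and let $G_i$ be the total transforms of the exceptional curves. The pullback of $L$ is numerically equivalent to
\[
w\,[\{t\}\times D]+a\,[\PP^1\times\{b\}]-\sum m_iG_i ,
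\]
where the $m_i$ are non-negative integers. Here $a$ is the degree of $L$ on a general curve $\{t\}\times D$. Such a curve is not contracted and its image meets $U$, so $a>0$.

The strict transform of each $\{t_j\}\times D$ is contracted. Hence $a=\sum_{i\in\Lambda_j}m_i$, where $\Lambda_j$ indexes the centers lying on the successive strict transforms of this curve. The sets $\Lambda_j$ are disjoint. Since $L$ is nef,
\[
0\ \le\ 2aw-\sum m_i^2\ \le\ 2aw-\sum m_i\ \le\ 2aw-na. \qedhere
\]
\end{proof}

We now fix a configuration of type $(r,k)$, with the notation of Section~\ref{sec:prelim}. The first step is to discard a few indices so that the remaining factors can be varied one at a time.

Let $d$ be the largest value of $\rho(I,J)$. By Proposition~\ref{prop:rank},
\begin{equation}\label{eq:d}
d\ \le\ 2k-3 .
\end{equation}
Take a pair $(I,J)$ with $\rho(I,J)=d$. There is a subset $I_0\subseteq I$ with at most $d$ elements for which $\rho(I_0,J)=d$. Since $\partial_t$ does not kill $x_{I_0}$, there is then a subset $J_0\subseteq J$ with $d-1$ elements such that $dx_{I_0}$ is injective on $\fD_{J_0}$. Let $M$ be the complement of $I_0\cup J_0$, and put $m=\#M$. Thus
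\begin{equation}\label{eq:rm}
r\ \le\ m+2d-1 .
\end{equation}
We may assume that $m>0$.

For $l\in M$, the space $\fD_{J_0\cup\{l\}}$ has dimension $d+1$. By the maximality of $d$, there is a unique vector field
\[
v_l\ \in\ \partial_l+\fD_{J_0}
\]
that kills $x_{I_0}$. For distinct $i,l\in M$, these fields satisfy
\begin{equation}\label{eq:commute}
dx_i(v_l)=0\qquad\text{and}\qquad[v_i,v_l]=0 .
\end{equation}
Indeed, $\rho(I_0\cup\{i\},J_0\cup\{l\})\le d$, so some non-zero element of $\fD_{J_0\cup\{l\}}$ kills both $x_{I_0}$ and $x_i$. It must be a multiple of $v_l$. As for the bracket, it lies in $\fD_{J_0}$ and kills $x_{I_0}$, so it is zero.

The line spanned by $dx_l(v_l)$ defines a lift
\[
y_l\colon\cC\dashrightarrow\mathcal Q_l
\]
of $x_l$. The function field of its image is generated by the functions $h\circ x_l$ and $v_l(h\circ x_l)$, for $h$ a local function on $\cA_l$. So \eqref{eq:commute} implies that
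\begin{equation}\label{eq:kills}
v_i\ \text{ kills }\ y_l\qquad\text{for distinct } i,l\in M .
\end{equation}
The indeterminacy locus of $y_l$ has codimension at least two, and $d\tau_l(v_l)=1$. After shrinking $S$, we may therefore assume that $y_l$ is a morphism and that no fiber $C$ of $\cC\to S$ maps into the zero locus of $d\tau_l$. Define
\[
w_l\ =\ \deg\big(y_l^*\cO(1)|_C\big).
\]
This is the degree of the polar divisor of the meromorphic section $dx_l(v_l)$ of $x_l^*T_{\cA_l}|_C$. It is positive by Lemma~\ref{lem:nef}. We have no control over the size of the $w_l$, but we will only need to compare them with one another. Renumber so that
\[
M=\{1,\dots,m\}\qquad\text{and}\qquad w_1\le\dots\le w_m .
\]

For $0\le l\le m$, let $\fN_l\subseteq\fD_{J_0}$ be the subspace of vector fields killing $y_1,\dots,y_l$. Let $F_l\subseteq F$ be the subfield generated over $K$ by the function fields of the images of $y_1,\dots,y_l$. Put
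\[
\delta_l=\dim_K\fN_{l-1}-\dim_K\fN_l,\qquad\text{so that}\qquad\sum_l\delta_l\le d .
\]
Call $l$ \emph{old} if $\fN_l=\fN_{l-1}$ and $F_l=F_{l-1}$, and \emph{new} otherwise. The index $1$ is new, and
\begin{equation}\label{eq:new}
\#\{\text{new indices}\}\ \le\ d+\log_2k .
\end{equation}
The old indices are controlled by the following estimate.

\begin{proposition}\label{prop:weights}
For $1\le j\le m$, one has
\[
\sum_{l\le j,\ l\ \mathrm{old}}w_l\ \le\ 4k\sum_{l\le j}\delta_lw_l .
\]
\end{proposition}

Granting this for the moment, we complete the proof of the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $\epsilon_l=1$ if $l$ is old and $\epsilon_l=0$ otherwise. Proposition~\ref{prop:weights} says that
\[
\sum_{l\le j}(4k\delta_l-\epsilon_l)\,w_l\ \ge\ 0\qquad(1\le j\le m).
\]
Multiply the $j$th inequality by $1/w_j-1/w_{j+1}\ge0$, where $1/w_{m+1}$ is interpreted as $0$, and add. The result is $\sum_l(4k\delta_l-\epsilon_l)\ge0$. So there are at most $4kd$ old indices. By \eqref{eq:rm} and \eqref{eq:new},
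\[
r\ \le\ (2d-1)+(d+\log_2k)+4kd\ =\ (4k+3)d-1+\log_2k ,
\]
and we conclude by \eqref{eq:d}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Let $B$ and $N$ be the sets of new and of old indices in $\{1,\dots,j\}$. Omitting old indices changes neither the spaces $\fN_l$ nor the fields $F_l$. In particular, $\fN_j$ and $F_j$ are already determined by $y_B=(y_l)_{l\in B}$.

Fix a very general point of $\prod_{i\notin J_0\cup N}T_i$, and let $S'$ be a connected component of the fiber of $S$ over it. Write $\pi\colon\cC'\to P'=\PP^1\times S'$ for the restricted family. The tangent bundle of $P'$ is generically spanned by $\fD_{J_0}$ and the $v_l$ with $l\in N$. For $l\in B$, the map $y_l$ sends $\cC'$ to a fixed variety $Q_l$ to which Lemma~\ref{lem:nef} applies. Pushing forward the fibers of $\pi$ by $y_B$ defines a morphism
\[
P'\longrightarrow\Sym^k\Big(\prod_{l\in B}Q_l\Big).
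\]
Let $Z$ be a projective resolution of the closure of its image. After shrinking $S'$, we get a dominant morphism $\gamma\colon P'\to Z$.

A vector field on $P'$ kills $\gamma$ if and only if it kills $y_B$. By \eqref{eq:kills}, it follows that generically
\begin{equation}\label{eq:kernel}
\ker d\gamma\ =\ \fN_j\ \oplus\ \big\langle v_l\mid l\in N\big\rangle .
\end{equation}
Therefore $\dim Z=\sum_{l\in B}\delta_l$. Fix a general point $s\in S'$. Put $C=\cC'_s$, and let $f\colon\PP^1\to Z$ be the restriction of $\gamma$ to $\PP^1\times\{s\}$. The proposition results from the two inequalities
\begin{align}
\sum_{l\in N}w_l\ &\le\ 2k\cdot\deg f^*T_Z ,\label{eq:lower}\\
\deg f^*T_Z\ &\le\ 2\sum_{l\in B}\delta_lw_l .\label{eq:upper}
\end{align}

We begin with \eqref{eq:lower}. By \eqref{eq:kernel}, the map
\[
\psi\colon P'\longrightarrow Z\times T_N
\]
given by $\gamma$ and the projection is dominant, and generically $\ker d\psi=\fN_j$. Put $n=\dim Z+\#N$ and $d\tau_N=\bigwedge_{l\in N}d\tau_l$, and consider the homomorphism
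\[
\Theta\colon\gamma^*K_Z\longrightarrow\Omega^n_{P'},\qquad\omega\longmapsto\gamma^*\omega\wedge d\tau_N .
\]
Its restriction to $\PP^1\times\{s\}$ is non-zero. Let $\nu(q)$ be the order of vanishing of this restriction at $q\in\PP^1$. On $\PP^1\times\{s\}$ the bundle $\Omega^n_{P'}$ is a direct sum of copies of $\cO$ and $\cO(-2)$, so its line subbundles have non-positive degree. Hence
\begin{equation}\label{eq:nu}
\sum_q\nu(q)\ \le\ \deg f^*T_Z .
\end{equation}
For $c\in C$, let $e(c)$ be the ramification index of $C\to\PP^1$ at $c$, and let $p_l(c)\ge0$ be the order of the pole of $dx_l(v_l)|_C$ at $c$. Thus $w_l=\sum_cp_l(c)$.

\begin{claim}
If $c\in C$ lies over $q\in\PP^1$, then $\sum_{l\in N}p_l(c)\le2e(c)\nu(q)$.
\end{claim}

Suppose first that $\nu(q)>0$. Since $s$ is general, there are local analytic coordinates in which $\pi$ is given near $c$ by $(u,s)\mapsto(u^{e(c)},s)$. Let $\omega$ be a local generator of $K_Z$ at $f(q)$. The pullback of $\Theta(\omega)$ to $\cC'$, viewed as a section of $\Omega^n_{\cC'}|_C$, vanishes at $c$ to order at most
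\[
e(c)\nu(q)+e(c)-1\ \le\ 2e(c)\nu(q).
\]
For $l\in N$, choose a holomorphic $1$-form $\alpha_l$ on $\cA_l$ near $x_l(c)$ such that the function $\beta_l=\alpha_l(dx_l(v_l))$ has order exactly $-p_l(c)$ on $C$ at $c$. The form $x_l^*\alpha_l-\beta_l\,d\tau_l$ vanishes on $v_l$ by construction. It vanishes on $v_i$ for $i\in N\setminus\{l\}$ by \eqref{eq:commute}, and on $\fN_j$ because $\fN_j$ kills $y_l$. By \eqref{eq:kernel} it is generically a combination of forms pulled back from $Z$, so its product with $\gamma^*\omega$ is zero. Therefore, on $\cC'$,
\[
\pi^*\gamma^*\omega\wedge\bigwedge_{l\in N}x_l^*\alpha_l\ =\ \Big(\prod_{l\in N}\beta_l\Big)\cdot\pi^*\Theta(\omega).
\]
The left-hand side is holomorphic at $c$. This proves the claim in the first case.

Now suppose that $\nu(q)=0$, and fix $l\in N$. We must show that $p_l(c)=0$. The map $\psi$ is a submersion at $(q,s)$. So this point has an analytic neighborhood of the form $U\times\Delta$, where $U\subseteq Z$ is open, $\gamma$ is the first projection, and $\Delta$ is a polydisc whose coordinates include the $\tau_i$ for $i\in N$. Let $v$ be the coordinate vector field $\partial/\partial\tau_l$ on $U\times\Delta$. Then $v-v_l$ lies generically in $\ker d\psi=\fN_j$, so $dx_l(v_l)=dx_l(v)$.

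Let $Y$ be the normalization of $Z$ in the subfield of $\CC(\cC')$ generated by $\CC(Z)$ and the function field of the image of $y_B$. This is a finite cover of $Z$, because each value of $y_B$ belongs to the cycle determined by the corresponding point of $Z$. Let $\cC''$ be the normalization of $P'$ in the compositum of $\CC(P')$ and $\CC(Y)$. It is the normalization of a component of $Y\times_ZP'$. Since $x_l$ is defined over $F_j$, it descends to a rational map on $\cC''$. This map is a morphism, because $\cC''$ is normal and $\cC'\to\cC''$ is finite and surjective.

Over $U\times\Delta$, the fiber product $Y\times_ZP'$ is $Y|_U\times\Delta$, which is already normal. So $\cC''$ is locally a product with $\Delta$, and $v$ is differentiation in one of the coordinates of $\Delta$. Hence $dx_l(v)$ is holomorphic. This completes the proof of the claim.

Summing the claim over all $c\in C$ gives $\sum_{l\in N}w_l\le2k\sum_q\nu(q)$. Together with \eqref{eq:nu}, this proves \eqref{eq:lower}.

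It remains to prove \eqref{eq:upper}. For $l\in B$, the line bundle $\cO(1)^{\boxtimes k}$ on $Q_l^k$ descends to a line bundle $L_l$ on $\Sym^kQ_l$. By Lemma~\ref{lem:nef}, it is nef and has positive degree on every curve meeting $\Sym^kQ_l^\circ$. Its degree on the composition of $f$ with $Z\to\Sym^kQ_l$ is $w_l$.

Write $B=\{l_1<\dots<l_b\}$. For $0\le a\le b$, let $Z_a$ be the image of $Z$ in
\[
\Sym^kQ_{l_1}\times\dots\times\Sym^kQ_{l_a},
\]
so that $Z_0$ is a point. The general fibers of $Z_a\to Z_{a-1}$ have dimension $\delta_{l_a}$, and $Z\to Z_b$ is generically finite.

Let $\cH$ be an irreducible component of $\Hom(\PP^1,Z)$ containing $f$. By \cite[Theorem~II.1.2]{Kollar},
\begin{equation}\label{eq:hom}
\dim\cH\ \ge\ \deg f^*T_Z+\dim Z .
\end{equation}
Since $s$ is general, $f$ passes through a general point of $Z$, and so does a general member of $\cH$. Let $\cH_a$ be the closure of the image of $\cH$ in $\Hom(\PP^1,Z_a)$. Then $\cH\to\cH_b$ is generically finite. We assert that, with $l=l_a$,
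\begin{equation}\label{eq:step}
\dim\cH_a-\dim\cH_{a-1}\ \le\ (2w_l+1)\,\delta_l .
\end{equation}

Take a general $g\in\cH_a$ and $2w_l+1$ general points of $\PP^1$. Evaluation at these points maps the fiber of $\cH_a\to\cH_{a-1}$ through $g$ to a product of $2w_l+1$ varieties of dimension $\delta_l$. If \eqref{eq:step} failed, this fiber would contain an irreducible curve through $g$ along which all the evaluations are constant. The maps to $Z_{a-1}$ are constant along this curve, so the maps to $\Sym^kQ_l$ form a non-constant family. They have $L_l$-degree $w_l$, the general one meets $\Sym^kQ_l^\circ$, and they agree at $2w_l+1$ points. This contradicts Lemma~\ref{lem:bb}.

Adding the inequalities \eqref{eq:step} gives
\[
\dim\cH\ \le\ 2\sum_{l\in B}\delta_lw_l+\dim Z ,
\]
and \eqref{eq:upper} follows from \eqref{eq:hom}.
\end{proof}

\section{Proof of Theorem~\ref{thmC}}

Fix $k$. Consider the points of $B_1\times\dots\times B_r$ at which the curves $X_i$ are all dominated by a smooth connected curve with a map of degree $k$ to $\PP^1$. They form a countable union of constructible sets. If none of these sets is dense, then a very general point lies outside their union. By Theorems~\ref{thm:two} and~\ref{thm:general}, it therefore suffices to construct a configuration of type $(r,k)$ when one of them contains a dense open set $U$.

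Choose a general point of $U$. Through its $i$th coordinate, choose a smooth connected curve $T_i\to B_i$ along which $\mathcal X_i$ is non-isotrivial. After shrinking $T_i$ and making a finite base change, we may assume that $\mathcal X_i$ has a section over $T_i$, and that its relative Jacobian is isogenous to a product of abelian schemes with simple geometric generic fibers. By the Torelli theorem, one of these factors is non-isotrivial. Call it $\cA_i$, and shrink $T_i$ so that its Kodaira--Spencer class is nowhere zero.

A curve generates its Jacobian, so the induced map $\mathcal X_i\to\cA_i$ is non-constant on every fiber. A dense open subset of $T=\prod T_i$ maps into $U$. Over each of its points there is thus a connected cover of $\PP^1$ of degree $k$ with non-constant maps to the fibers of all the $\cA_i$. Such data are parametrized by countably many varieties, and one of them must dominate $T$. Passing to a multisection and shrinking it, we obtain the required configuration. \qed

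\begin{remark}\label{rem:voisin}
Suppose that a very general principally polarized abelian variety of dimension $g$ contains a curve of gonality $k$. Then every member of a dense open subset of the moduli space is generated by an irreducible curve of gonality at most $k$. Hecke orbits are dense, so this open set meets some Hecke translate of the locus of products of $g$ elliptic curves. Theorem~\ref{thmB} then gives $k>\sqrt{g/8}$. This recovers the unboundedness theorem of \cite{Voisin}, though with a weaker rate than \cite{Martin}.
\end{remark}

We do not expect the bound in Theorem~\ref{thmB} to be optimal. Taking fiber products over $\PP^1$ of the curves in Remark~\ref{rem:three} gives
\[
\gon(E_1,\dots,E_r)\ \le\ 2^{\lceil r/3\rceil}
\]
for arbitrary elliptic curves, and we know of no subexponential construction.

\begin{question}
Does $\gon(E_1,\dots,E_r)$ grow exponentially with $r$ when the $E_i$ are very general?
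\end{question}

\end{document}
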